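\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Varieties with the bounded extension property]
{A characterisation of the singular varieties\\ with the bounded
extension property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D\subset\cc^n$ be a strictly pseudoconvex domain, and $V$ an
analytic subset of a neighbourhood of $\overline D$ with arbitrary
singularities. We determine when Henkin's extension theorem holds for
$V$. Every bounded holomorphic function on $V\cap D$ has a bounded
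extension to $D$ if and only if the schemes obtained by rescaling $V$
at the boundary are reduced inside the limit domain. For a weighted
homogeneous variety in the ball, this condition depends only on the
singularities away from the origin. It holds for all unions of linear
subspaces and for generic determinantal varieties, and it fails for
some normal cones.
\end{abstract}

\maketitle

\section{Introduction}

By Cartan's Theorem~B, every holomorphic function on an analytic subset
$V$ of a pseudoconvex domain $D$ extends to the whole domain. The
theorem gives no control on the size of the extension. One says that
$V$ has the \emph{bounded extension property} in $D$ if bounded
functions always have bounded extensions; see \cite{AKM}, for example.
Henkin \cite{He} proved this property when $D$ is strictly pseudoconvex
and $V$ is a submanifold of a neighbourhood of $\overline D$ which
meets $\partial D$ transversally. The transversality assumption was
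later removed by Amar and by Henkin and Leiterer; see \cite{Am,HL}.

The situation changes when $V$ has singular points on $\partial D$.
Diederich and Mazzilli \cite{DM} have found an algebraic hypersurface
in the ball of $\cc^3$ carrying a bounded holomorphic function which
does not even have a square integrable extension. Alexandre and
Mazzilli \cite{AM1} have studied singular hypersurfaces transversal to
the boundary of a strictly convex domain. They give necessary
conditions, in terms of divided differences, for a given function to
extend boundedly, and they prove in $\cc^2$ that these conditions yield
an extension in $BMO$. Hypersurfaces in higher dimensions are treated
in \cite{AM2}.

These results impose additional conditions on the function. They leave
open the problem of deciding for which varieties no such condition is
needed, that is, of finding the exact range of validity of Henkin's
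theorem. The purpose of this paper is to solve that problem for all
analytic sets defined near $\overline D$, with no restriction on their
dimension, their singularities or their position with respect to
$\partial D$. The answer is expressed through limits of rescaled copies
of $V$. These limits have to be taken as ideals, because the
obstruction lies in their nilpotent structure.

\begin{definition}\label{def}
Let $V_k$ be analytic subsets of open sets which exhaust $\cc^n$, in
the sense that each compact set lies in almost all of them. The
sequence $V_k$ \textbf{converges} to an ideal
$J\subset\cc[x_1,...,x_n]$ if:
\begin{enumerate}
\item[(L1)] $J$ has generators $p_i$ which are locally uniform limits
of holomorphic functions $p_{i,k}$, defined on open sets exhausting
$\cc^n$ and vanishing on $V_k$;
\item[(L2)] whenever $g_k$ are holomorphic on a fixed open set
$\Omega$, vanish on $V_k\cap\Omega$, and converge locally uniformly to
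$g$ along a subsequence, we have $g\in J\cO_x$ for all $x\in\Omega$.
\end{enumerate}

An analytic set $V$ is \textbf{reduced at all scales} at a point $p$ if
the limit of every convergent sequence $(V-b_k)/s_k$, with $b_k\to p$
and $s_k\to0^+$, is a radical ideal.
\end{definition}

The limit $J$ is clearly unique, and the unit ideal counts as radical.
Throughout the paper, $D=\{\rho<0\}$ is a bounded strictly pseudoconvex
domain with $C^\infty$ defining function $\rho$, and $\delta=-\rho$. A
function on $V\cap D$ is holomorphic if it is locally the restriction
of an ambient holomorphic function. For each $a\in D$ we choose a
unitary matrix $A_a$, whose first column is the unit gradient of $\rho$
if $d\rho(a)\neq0$, and we put
\begin{equation}\label{chart}
\varphi_a(x):=a+A_a\big(\delta(a)\,x_1,\ \delta(a)^{1/2}x'\big),
\qquad x=(x_1,x')\in\cc\times\cc^{n-1}.
\end{equation}
If $a_k\to p\in\partial D$ and the matrices $A_{a_k}$ converge, then
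$\rho\circ\varphi_{a_k}/\delta(a_k)$ converges with all its derivatives
to a polynomial
$$\rho_\infty(x)=-1+c\,\re x_1+\re\mathsf q(x')+\mathsf h(x'),$$
where $c>0$, $\mathsf q$ is a quadratic form and $\mathsf h$ is a
positive Hermitian form. The domain $H=\{\rho_\infty<0\}$ is
biholomorphic to the ball. If moreover $\varphi_{a_k}^{-1}(V)$
converges to $J$, we call $(H,J)$ a \textbf{boundary limit} of $(D,V)$
at $p$. Finally, a Bloch function is a holomorphic function whose
differential is bounded in the Kobayashi metric.

\begin{theorem}[\textbf{Main}]\label{main}
Let $D\subset\cc^n$ be a bounded strictly pseudoconvex domain with
smooth boundary, and $V$ any analytic subset of a neighbourhood of
$\overline D$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] Every bounded holomorphic function on $V\cap D$ extends to a
bounded holomorphic function on $D$.
\item[(b)] There is a bounded linear extension operator from
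$H^\infty(V\cap D)$ into $H^\infty(D)$.
\item[(c)] Every holomorphic function on $V\cap D$ which is continuous
on the closure of $V\cap D$ extends to a Bloch function on $D$.
\item[(d)] For every boundary limit $(H,J)$ of $(D,V)$ and every
$x\in H$, the ideal $J\cO_x$ is radical.
\end{enumerate}
\end{theorem}

In particular, the bounded extension property is local on $\partial D$,
and the class of varieties does not grow if one only asks for
extensions in $BMO$. Theorem~\ref{main} is proved in
Section~\ref{section:main}. Under a transversality assumption the
domain disappears from the criterion, and only the singularities of $V$
remain.

\begin{theorem}[\textbf{Transversal Varieties}]\label{thm:trans}
Let $D$ and $V$ be as above. Assume that near each $p\in V\cap\partial
D$ there is a holomorphic vector field $\xi$, tangent to $V$, with
$\partial\rho(\xi)\neq0$ at $p$. Then $V$ has the bounded extension
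property in $D$ if and only if it is reduced at all scales at every
point of $V\cap\partial D$.

In particular, a subvariety of $\cc^n$ which is weighted homogeneous
with positive weights has the bounded extension property in the unit
ball if and only if it is reduced at all scales away from the origin.
\end{theorem}

The proof of Theorem~\ref{thm:trans} is given in
Section~\ref{section:trans}.

Extension from singular sets has also been studied in weighted
$L^2$-spaces. The Ohsawa--Takegoshi--Manivel theorem \cite{De} applies
to functions which vanish sufficiently on the singular locus, and
Pingali and Varolin \cite{PV} have given sufficient conditions for
extension from singular hypersurfaces in Bargmann--Fock spaces. We use
the first of these results for a rough preliminary estimate.

Several other known techniques enter our proofs. The rescaling
\eqref{chart} comes from Pinchuk's scaling method \cite{Pi}, and the
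analysis of a singular variety on the corresponding Kor\'anyi balls is
central in \cite{AM1}. Local extensions are glued by the classical
scheme of cohomology with bounds \cite[\S7.6]{Ho}, with the kernels of
Berndtsson and Andersson \cite{BA}. The constants in that scheme must
not depend on the scale, and we achieve this by combining the local
flattening theorem \cite{HLT} with Douady's privileged neighbourhoods
\cite{Do}.

The criterion is made explicit in Section~\ref{final}. For
hypersurfaces, being reduced at all scales amounts to an inequality for
the gradient of the equation, and for curves it means that the tangent
cone is reduced. We also show there that every finite union of linear
subspaces has the bounded extension property in the ball, and we
determine the hypersurfaces with double points which have the property
in every strictly pseudoconvex domain.

\section{Proof of Main Theorem}\label{section:main}

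We fix a connected Stein neighbourhood $U$ of $\overline D$ in which
$V$ is analytic, and we denote by $\cI$ the sheaf of germs vanishing on
$V$. We may assume that $V\neq U$ and $V\cap D\neq\emptyset$, since
otherwise (a)--(d) all hold trivially. The Euclidean ball is written
$B(x,r)$, and $B_r=B(0,r)$.

We start with three results on rescalings. Let $\beta_1,...,\beta_n$ be
positive integers; only $\beta=(2,1,...,1)$ and $\beta=(1,...,1)$ will
be used. A \emph{chart of size} $\tau\in(0,1/2]$ is a map
\begin{equation}\label{genchart}
\varphi(x)=a+A(\tau^{\beta_1}x_1,...,\tau^{\beta_n}x_n),
\qquad A\hbox{ unitary}.
\end{equation}
The first result is an inequality of Bernstein type; compare \cite{RY}.

\begin{lemma}\label{growth}
Let $K\subset U$ be compact and $\mathcal F\subset\cO(U)$ a finite
dimensional space. There are constants $C$ and $m$ such that, for all
$w\in\mathcal F$, all charts with $\varphi(\overline B_1)\subset K$ and
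all $x\in\varphi^{-1}(K)$,
$$|w(\varphi(x))|\leq C\min\{1+|x|,\,1/\tau\}^m\,
\|w\circ\varphi\|_{L^2(B_1)}.$$
\end{lemma}

\begin{proof}
Choose $t_0\leq1/2$ so that the closed $2t_0$-neighbourhood $K'$ of $K$
lies in $U$, and normalise $\max_{K'}|w|=1$. Let $\varphi_t$ be the map
\eqref{genchart} with $t$ in place of $\tau$, and
$M(t)=\sup_{B_1}|w\circ\varphi_t|$. For complex $t$, the function $\log
M(t)$ is subharmonic and radial, so it is an increasing convex function
of $\log|t|$. We have $M(2t_0)\leq1$. The identity theorem and
compactness in $(w,a,A)$ give $M(t_0)\geq2^{-m}$ for some fixed $m$.
Hence
$$M(t)\leq(t/t')^mM(t')\quad\hbox{for}\quad0<t'\leq t\leq t_0.$$
It follows that $1\leq C\tau^{-m}M(\tau/2)$. Now put $t=\tau(1+|x|)$.
If $t\leq t_0$, then $|w(\varphi(x))|\leq M(t)\leq
C(1+|x|)^mM(\tau/2)$. If $t>t_0$, the same bound follows from the
previous one. Finally, $M(\tau/2)\leq C\|w\circ\varphi\|_{L^2(B_1)}$ by
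the mean value inequality.
\end{proof}

The lemma also holds for functions with values in a finite dimensional
space $E$, with constants independent of the Hermitian norm $\|\cdot\|$
chosen on $E$. Indeed, the coordinates in any orthonormal basis lie in
one fixed finite dimensional space. A chart and a norm on $E$ induce a
Hermitian norm on every finite dimensional space $W\subset\cO(U,E)$,
namely
\begin{equation}\label{norm}
\|w\|^2:=\int_{B_1}\|w(\varphi(x))\|^2\,dx.
\end{equation}

\begin{theorem}\label{division}
Let $\cR\subset\cO_U\otimes E$ be a coherent subsheaf, $K\subset U$ a
compact set, and $R,m\geq1$ integers. There is a finite dimensional
space $W\subset\cR(U)$ with the following property. Given
$x_0\in\overline B_R$ and a small $r>0$, there are $r'\in(0,r)$ and
$C$ such that, for every chart with $\varphi(\overline B_R)\subset K$
and every Hermitian norm with $\tau^m|e|\leq\|e\|\leq\tau^{-m}|e|$ on
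$E$, each bounded section $g$ of $\varphi^*\cR$ on $B(x_0,r)$ can be
written as
$$g=\sum_iu_i\cdot(w_i\circ\varphi)\quad\hbox{on }B(x_0,r'),
\qquad\hbox{with}\quad|u_i|\leq C\sup\|g\|.$$
Here $(w_i)$ is an orthonormal basis of $W$ for \eqref{norm}, and the
$u_i$ are holomorphic functions which depend linearly on $g$.
\end{theorem}

\begin{proof}
The conclusion is unchanged if the norm is multiplied by a constant, so
we may write $\|e\|=|\Gamma e|$ with $\tau^{2m}\leq\Gamma\leq1$. Put
$\Gamma'=\tau^{2m}\Gamma^{-1}$. Consider the complex parameters
$s=(a,A,\tau,\Gamma,\Gamma')$ such that $A$ is invertible,
$\Gamma\Gamma'=\tau^{2m}$, and the map $\varphi_s$ given by
\eqref{genchart} sends $\overline B_R$ into $U$. Let $S$ be the reduced
space formed by those components of this analytic set on which
$\tau\not\equiv0$. The data of the theorem lie in a compact subset
$S_0\subset S$. Choose a matrix $M$ whose $N$ columns belong to
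$\cR(U)$ and generate $\cR$ near $K$. Let $\cQ$ be the cokernel of
$$M_s(x):=\Gamma\,M(\varphi_s(x))$$
on a neighbourhood of $S\times\overline B_R$. Over $\{\tau\neq0\}$ both
$\varphi_s$ and $\Gamma$ are invertible, so $\cQ$ is a locally trivial
family there, and in particular it is flat over $S$.

We use the local flattening theorem \cite{HLT}. Given a morphism $X\to
S$, a point $s\in S$ and a compact subset of the fibre $X_s$, it
provides finitely many maps $S_\alpha\to S$, composed of local blow-ups
with nowhere dense centres, and compact sets $K_\alpha\subset S_\alpha$
whose images cover a neighbourhood of $s$, such that the strict
transforms of $X$ are flat over $S_\alpha$ at all points above the given
compact set. We apply it to the space with structure sheaf
$\cO\oplus\cQ$, where $\cQ^2=0$. Since flatness is an open condition
\cite{Fr} and $S_0$ is compact, we obtain finitely many compact sets
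$K_\alpha\subset S_\alpha$, whose images cover $S_0$, such that the
strict transform $\cQ_\alpha$ of $\cQ$ is flat over $S_\alpha$ near
$K_\alpha\times\overline B_R$.

A flat sheaf has no torsion over the base. Thus $\cQ_\alpha$ has no
$\tau$-torsion, and it agrees with the pull-back of $\cQ$ over
$\{\tau\neq0\}$. Therefore $\cQ_\alpha=(\cO\otimes E)/\cN$, where
$$\cN=\{\sigma:\ \tau^l\sigma\in M_s\cO^N\hbox{ for some }l\}.$$

We claim that, near each $(s_0,x_0)\in K_\alpha\times\overline B_R$,
the sheaf $\cN$ has finitely many generators of the form
\begin{equation}\label{generators}
\sigma_j=\tau^{-l}M_sv_j,\qquad v_j\in\cO_{S_\alpha,s_0}[x]^N,
\end{equation}
which are holomorphic near $\{s_0\}\times\overline B_R$. This is clear
if $\tau(s_0)\neq0$. Otherwise choose $l$ with $\tau^l\cN\subset
M_s\cO^N$ at $(s_0,x_0)$, and let $\mathsf
A=\cO_{S_\alpha,s_0}/(\tau^l)$. The stalk of $\cN$ consists of the germs
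$\tau^{-l}M_sv$ with $M_sv\equiv0$ modulo $\tau^l$. Since
$\varphi_s(x)\equiv a$ modulo $\tau$, the matrix $M_s$ is congruent
modulo $\tau^l$ to a polynomial in $x$. The analytic local ring
$\mathsf A\{x-x_0\}$ is flat over $\mathsf A[x]$, because it has the
same completion as the corresponding localisation of $\mathsf A[x]$.
Hence the solutions $v$ are generated by $\tau^l\cO^N$ and by
polynomial solutions. For the latter the congruence is a polynomial
identity, valid for all $x$, and the claim follows.

By compactness, we can take the degrees of all the $v_j$ to be at most
some fixed number $d$. We define
$$W:=\{Mv:\ v\hbox{ is a vector of polynomials of degree at most }d\}.$$
As $\varphi_s$ is affine, for $\tau(s)\neq0$ we have
$\sigma_j(s,\cdot)=\Gamma\,w_{j,s}\circ\varphi_s$ with $w_{j,s}\in W$.
The norms \eqref{norm} of the $w_{j,s}$ are bounded for $s$ near $s_0$.

Now fix $x_0$ and $r$. By compactness again, it suffices to find $r'$
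and $C$ which work for $s$ near a given $s_0\in K_\alpha$. Since
$\cQ_\alpha$ is flat and the fibres of $S_\alpha\times\cc^n$ are smooth,
the matrix $\sigma=(\sigma_j)$ begins a finite free resolution of
$\cQ_\alpha$ near $(s_0,x_0)$, which restricts to a resolution on the
fibre over $s_0$. By Douady's theorem \cite[\S7]{Do}, the point $x_0$
has arbitrarily small compact polycylinder neighbourhoods $\Pi$ on
which this last resolution induces a split complex, exact in positive
degrees, of Banach spaces of functions continuous on $\Pi$ and
holomorphic inside. Take $\Pi\subset B(x_0,r)$. Let $d_s$ be the
differential for the parameter $s$, and $\mathsf k$ a bounded homotopy
for $d_{s_0}$. In positive degrees, $\Theta_s=\mathsf kd_s+d_s\mathsf k$
is close to the identity and commutes with $d_s$. Consequently
$$y=\sigma(s,\cdot)\,\Theta_s^{-1}\mathsf k\,y\quad\hbox{for all $y$ in
the range of }\sigma(s,\cdot).$$
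Cartan's Theorem~B on $\Pi$ shows that $y=\Gamma g$ lies in this range.
Thus $g$ is a combination of the $w_{j,s}\circ\varphi_s$ with
coefficients linear in $g$ and bounded by $C\sup\|g\|$. We finish by
expanding the $w_{j,s}$ in the basis $(w_i)$.
\end{proof}

\begin{lemma}\label{limits}
{\rm(i)} If $\varphi_k$ are charts whose centres lie in a compact
subset of $U$ and whose sizes tend to zero, then $\varphi_k^{-1}(V)$
has a convergent subsequence.

{\rm(ii)} Suppose that $V'_k$ converges to $J'$ in $\cc^{n'}$, and that
holomorphic maps $\psi_k$ converge locally uniformly to a surjective
affine map $\ell:\cc^n\to\cc^{n'}$. Then $\psi_k^{-1}(V_k')$ converges
to the ideal $\ell^*J'$ generated by $J'\circ\ell$.
\end{lemma}

\begin{proof}
(i) Let $K$ be a compact neighbourhood of the closure of the set of
centres. For each integer $R$, let $W^R\subset\cI(U)$ be the space
given by Theorem~\ref{division} with $E=\cc$. For each large $k$,
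choose an orthonormal basis of $W^R$ and compose it with $\varphi_k$.
By Lemma~\ref{growth} and the theorems of Montel and Liouville, all
these functions converge to polynomials along a diagonal subsequence.
The ideal $J$ which these polynomials generate satisfies (L1). For
(L2), we divide $g_k$ near $x$ by means of Theorem~\ref{division}, and
apply Montel's theorem to the coefficients.

(ii) Condition (L1) is obtained by composition. Condition (L2) is
local. Choose a linear map $t$ such that $(\ell,t)$ is invertible.
Using $(\psi_k,t)$ as local coordinates, we may assume that
$\psi_k=\ell$ is a coordinate projection. The Taylor coefficients of
$g_k$ with respect to $t$ vanish on $V_k'$, so those of $g$ lie in
$J'\cO$. Krull's intersection theorem then gives $g\in(\ell^*J')\cO_x$.
\end{proof}

Another choice of $\rho$ or of the matrices $A_a$ changes the boundary
limits only by linear isomorphisms, by part (ii). We may therefore
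choose $\rho$ conveniently. By Forn{\ae}ss' theorem \cite{Fo}, we can
take for $\rho$ the pull-back of a strictly convex function under a
holomorphic embedding. Hefer's lemma then gives a smooth map
$\eta(z,\zeta)$ on a neighbourhood of $\overline D\times\overline D$,
holomorphic in $z$, with $\eta(\zeta,\zeta)=\partial\rho(\zeta)$ and
such that
$$\Phi(z,\zeta):=\delta(\zeta)+\langle\eta,\zeta-z\rangle
\quad\hbox{satisfies}\quad
2\re\Phi\geq\delta(z)+\delta(\zeta)+c|z-\zeta|^2.$$
Fix a compact neighbourhood $K\subset U$ of $\overline D$, and let
$T_a$ be the linear part of $\varphi_a$. After multiplying $\rho$ and
$\eta$ by a small constant, we have $\delta\leq1/4$,
$\varphi_a(\overline B_2)\subset\{\delta\geq\delta(a)/2\}$ and
$D+T_a\overline B_1\subset K$ for all $a\in D$.

We recall some standard estimates. Put $\Delta=|\Phi(z,\zeta)|$ and
$\Lambda=\Delta/\delta(\zeta)$. Then
$$\Delta(z,\zeta)\approx\delta(z)+\delta(\zeta)+
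|\langle\partial\rho(\zeta),z-\zeta\rangle|+|z-\zeta|^2.$$
Hence $\Delta$ is symmetric and satisfies the triangle inequality, both
up to constant factors, and $\{\zeta:\Delta(z,\zeta)\leq t\}$ has volume
$O(t^{n+1})$. A dyadic decomposition gives
\begin{equation}\label{integral}
\int_D\Lambda^{-n-1}\Big(\frac{\delta(z)}{\Delta}\Big)^{1/4}d\mu(\zeta)
\lesssim1,\qquad\hbox{where}\quad d\mu=\delta^{-n-1}d\,{\rm vol}.
\end{equation}
The first columns of $A_z$ and $A_\zeta$ differ by $O(\Delta^{1/2})$,
and so \eqref{chart} yields
\begin{equation}\label{transition}
1+|\varphi_\zeta^{-1}(z)|\lesssim\Lambda\qquad\hbox{and}\qquad
\|T_\zeta^{-1}T_z\|\lesssim\Lambda\,(\delta(z)/\Delta)^{1/2}.
\end{equation}

Lengths and norms of forms on $D$ are measured from now on in the
complete metric $\kappa=\partial\dbar(-\log\delta)$, which is
comparable to the Kobayashi metric. We denote its distance by $d$ and
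its balls by $P(a,r)$. The functions $\rho\circ\varphi_a/\delta(a)$ are
bounded in $C^3(B_1)$, and $\varphi_a^*\kappa$ is uniformly comparable
to the Euclidean metric on $B_1$. If $d(z,\zeta)$ is bounded, then
$\Delta\approx\delta(z)\approx\delta(\zeta)$. In general, moving both
points along the inner normals to a depth comparable to $\Delta$ and
joining them there, one obtains (see also \cite{BB})
\begin{equation}\label{distance}
d(z,\zeta)\leq C\log\frac{C\Delta^2}{\delta(z)\delta(\zeta)}.
\end{equation}

The next result glues local extensions. It controls the differential of
the global extension by a weight, and it will be applied with two
different weights.

\begin{theorem}\label{gluing}
Let $r>0$, and let $\omega$ be a positive continuous function on $D$
with
\begin{equation}\label{weight}
\omega(\zeta)\leq C_0\,\omega(z)\,\Lambda^{m_0}\,
(\Delta/\delta(z))^{1/4}\qquad\hbox{for all }z,\zeta\in D.
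\end{equation}
Let $f$ be holomorphic on $V\cap D$. Suppose that for every $a\in D$ we
are given $h_a\in\cO(P(a,r))$ with $|h_a|\leq\omega(a)$ and $h_a=f$ on
$V\cap P(a,r)$. Then $f$ has an extension $F\in\cO(D)$, linear in the
family $(h_a)$, with $|dF|\leq C\omega$. The constant $C$ depends only
on $D$, $V$, $r$, $C_0$ and $m_0$.
\end{theorem}

\begin{proof}
We first resolve $\cI$ by trivial bundles with variable norms. Put
$W_0=\cc$ and $\cR_0=\cI$. Suppose that we have a finite dimensional
space $W_q$, a coherent subsheaf $\cR_q\subset\cO_U\otimes W_q$, and
Hermitian norms $\|\cdot\|_a$ on $W_q$ such that, for some $m$,
\begin{equation}\label{tempered}
\|w\|_z\lesssim\Lambda^m\|w\|_\zeta\qquad\hbox{for all }z,\zeta\in D.
\end{equation}
Fixing one of the two points, we see that $\|\cdot\|_a$ is bounded
above and below by powers of $\delta(a)$. So Theorem~\ref{division}
applies with $R=1$, and gives a space $W_{q+1}\subset\cR_q(U)$. We endow
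it with the norms \eqref{norm} defined by $\varphi_a$ and
$\|\cdot\|_a$. They satisfy \eqref{tempered} with a larger $m$, by
Lemma~\ref{growth} and \eqref{transition}. Let
$$\varepsilon:\cO\otimes W_{q+1}\to\cR_q,\qquad
\varepsilon(u\otimes w)=uw,$$
and let $\cR_{q+1}$ be its kernel. We continue up to $W_n$. Notice that
$\varepsilon^2=0$.

Next we construct radii $r=r_0>...>r_n>0$ and holomorphic maps
$$h^q(a_0,...,a_q):P(a_0,r_q)\to W_q,$$
defined whenever the mutual distances of the $a_i$ are less than $r_q$,
such that
$$h^0(a)=h_a,\qquad\varepsilon h^{q+1}=\check\delta h^q,\qquad
\|h^q(a_0,...,a_q)\|_{a_0}\lesssim\omega(a_0).$$
Here $\check\delta$ is the \v Cech coboundary. If $h^q$ is known and
$a_0,...,a_{q+1}$ have mutual distances less than $r_q/2$, then
$\check\delta h^q$ is a section of $\cR_q$ on $P(a_0,r_q/2)$. Its norm is
$O(\omega(a_0))$ by \eqref{weight} and \eqref{tempered}, and
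Theorem~\ref{division} with $x_0=0$ produces $h^{q+1}$.

Choose a partition of unity $\chi_j$, subordinate to balls
$P(a_j,r_n/2)$ of bounded overlap, with $|d\chi_j|\lesssim1$. The
$W_q$-valued $(0,q)$-forms
$$u_q:=\sum_{j_0,...,j_q}h^q(a_{j_0},...,a_{j_q})\,\chi_{j_0}\,
\dbar\chi_{j_1}\wedge...\wedge\dbar\chi_{j_q}$$
satisfy $\|u_q(z)\|_z\lesssim\omega(z)$. We have $u_0=f$ on $V\cap D$,
and $\dbar u_q=\varepsilon u_{q+1}$ for $q<n$ because $\sum\chi_j=1$.

We now solve the resulting $\dbar$-equations. Put
$$s=\sum_{j,k}\kappa_{j\bar k}(\zeta)\,\overline{(\zeta_k-z_k)}\,
d\zeta_j\qquad\hbox{and}\qquad
Q=\frac1{\delta(\zeta)}\sum_j\eta_j(z,\zeta)\,d\zeta_j,$$
so that $1+\langle Q,\zeta-z\rangle=\Phi/\delta(\zeta)$. For a large
integer $N$, consider the kernel
$$\cK(z,\zeta)=\sum_{k=0}^{n-1}c_{k}
\Big(\frac{\delta(\zeta)}{\Phi}\Big)^{N+k}\,
\frac{s\wedge(\dbar Q)^k\wedge(\dbar s)^{n-1-k}}
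{\langle s,\zeta-z\rangle^{n-k}}.$$
Since $Q$ is holomorphic in $z$, the weighted Koppelman formula of
\cite{BA} says that, with the appropriate constants and signs, the
corresponding integral operator satisfies
$\alpha=\dbar\cK\alpha+\cK\dbar\alpha$ for smooth compactly supported
$(0,q)$-forms with $q\geq1$.

To estimate the kernel at $(z,\zeta)$, we express both variables in the
affine chart $\varphi_\zeta$, and put $x=\varphi_\zeta^{-1}(z)$. In this
chart $\langle s,\zeta-z\rangle\approx|x|^2$ and $|s|\lesssim|x|$. The
forms $\dbar s$, $Q$, $\dbar Q$ and their first derivatives in $x$ are
$O(1+|x|)$. For $Q$, this holds because
$\eta=\partial\rho(\zeta)+O(|z-\zeta|)$ and
$\|T_\zeta\|\leq\delta(\zeta)^{1/2}$. By \eqref{transition} we get, in
this chart,
\begin{equation}\label{kernel}
|\cK|+|x|\,|\nabla_x\cK|\lesssim\Lambda^{C-N}|x|^{1-2n},
\end{equation}
where the exponent $C$ does not depend on $N$. In particular, $\cK$
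vanishes to high order as $\zeta\to\partial D$. A cut-off argument then
shows that $\cK\alpha$ is smooth and $\dbar\cK\alpha=\alpha$ for smooth
$\dbar$-closed forms of a given polynomial growth, once $N$ is large.

Let $\alpha$ be a $W_q$-valued $(0,q)$-form with
$\|\alpha(\zeta)\|_\zeta\lesssim\omega(\zeta)$, and suppose that
$q\geq2$. The relevant part of $\cK$ contains at least one differential
$d\overline x$. By \eqref{transition}, passing to the chart $\varphi_z$
gains a factor $(\delta(z)/\Delta)^{1/2}$ and costs a power of
$\Lambda$. Using \eqref{tempered}, \eqref{weight} and \eqref{integral},
we obtain for large $N$
\begin{equation}\label{estimate}
\|\cK\alpha(z)\|_z\lesssim\int_D\frac{\Lambda^{C'-N}}{|x|^{2n-1}}
\Big(\frac{\delta(z)}\Delta\Big)^{1/2}\omega(\zeta)\,d\mu(\zeta)
\lesssim\omega(z).
\end{equation}
The region $|x|\leq1$ is harmless here, for there $\Lambda\approx1$ and
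$|x|\approx|\varphi_z^{-1}(\zeta)|$.

Define $\alpha_n=u_n$ and
$\alpha_{q-1}=u_{q-1}-\varepsilon\cK\alpha_q$. By descending induction
these forms are $\dbar$-closed, since
$\dbar\alpha_{q-1}=\varepsilon(u_q-\alpha_q)=0$. The map $\varepsilon$
is uniformly bounded in the norms $\|\cdot\|_z$ by the mean value
inequality. So \eqref{estimate} gives
$\|\alpha_q(z)\|_z\lesssim\omega(z)$ for all $q\geq1$. The function
$$F:=\alpha_0=u_0-\varepsilon\cK\alpha_1$$
is holomorphic and linear in $(h_a)$. It equals $f$ on $V\cap D$,
because the elements of $W_1$ vanish on $V$.

It remains to estimate $dF$ at a point $z_0$. Write
$\alpha_1=\alpha'+\alpha''$, where $\alpha'$ is the restriction of
$\alpha_1$ to $P(z_0,2)$. On $P(z_0,1)$, both $u_0$ and
$\varepsilon\cK\alpha'$ are $O(\omega(z_0))$. The remaining term is
$$\varepsilon\cK\alpha''(z)=\int_{D\setminus P(z_0,2)}
\cK(z,\zeta)\wedge\alpha_1(\zeta)(z),$$
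where the coefficients of $\alpha_1(\zeta)$, which belong to $W_1$, are
evaluated at $z$. By Lemma~\ref{growth} and Cauchy's inequalities,
these coefficients and their derivatives in $x$ are
$O(\Lambda^m\omega(\zeta))$. Moreover $|x|\gtrsim1$ in this integral.
We differentiate under the integral sign and use \eqref{kernel}.
Passing from $\nabla_x$ to the chart $\varphi_z$ gains the factor
$(\delta(z)/\Delta)^{1/2}$ again, so the differential of
$\varepsilon\cK\alpha''$ is bounded by an integral of the form
\eqref{estimate}. Thus the oscillation of $F$ on $P(z_0,1)$ is
$O(\omega(z_0))$, and Cauchy's inequalities give
$|dF(z_0)|\lesssim\omega(z_0)$.
\end{proof}

We also need a rough bound for local extensions, valid for every $V$.

\begin{lemma}\label{rough}
There are $r_*>0$ and $m$ such that the quantity
$$N_a(f):=\inf\big\{\sup|h|:\ h\in\cO(P(a,r_*)),\ h=f\hbox{ on }
V\cap P(a,r_*)\big\}$$
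satisfies $N_a(f)\lesssim\delta(a)^{-m}\sup|f|$ for all $a\in D$ and
$f\in H^\infty(V\cap D)$.
\end{lemma}

\begin{proof}
Let $\sup|f|\leq1$. We use the following case of the
Ohsawa--Takegoshi--Manivel theorem \cite{De}. If $\Omega$ is a bounded
pseudoconvex domain, and $g:\Omega\to\cc^c$ is bounded, holomorphic and
submersive along $Y=\{g=0\}$, then every $v\in\cO(Y)$ has a holomorphic
extension whose $L^2(\Omega)$-norm is at most a constant times the
$L^2(Y)$-norm of $v/|dg_1\wedge...\wedge dg_c|$.

Let $V_i$ be one of the finitely many irreducible components of $V$
which meet $\overline D$, and let $c$ be its codimension. Choose
$g\in\cO(U)^c$ vanishing on $V_i$, with a Jacobian minor of order $c$
which is not identically zero on $V_i$. Let $\theta_i$ be the product
of this minor with a function which vanishes on all other components of
$V$ and of $\{g=0\}$, but not identically on $V_i$. We apply the
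extension theorem to $v=\theta_if$ on
$\Omega=D\setminus\{\theta_i=0\}$. The extension $G_i$ is bounded in
$L^2$, hence holomorphic on $D$. Put $\theta=\sum\theta_i^2$ and
$G=\sum\theta_iG_i$. Then $G=\theta f$ on $V\cap D$, we have
$|G|\lesssim\delta^{-n}$, and $\{\theta=0\}$ is nowhere dense in $V\cap
D$.

Since $f$ is holomorphic, $G$ is a section of $\cR=\cI+\theta\cO$.
Theorem~\ref{division} gives $G=\sum u_iw_i$ on a ball $P(a,r_*)$ of
fixed radius, with $|u_i|\lesssim\delta(a)^{-n}$. By Cartan's Theorem~B
there is a linear map $w\mapsto w'$ from $W$ into $\cO(U)$ with
$w=\theta w'$ on $V$. Lemma~\ref{growth} bounds $\sup_K|w_i|$, and so
$\sup_K|w_i'|$, by a power of $1/\delta(a)$. The function $h=\sum
u_iw_i'$ is the required local extension.
\end{proof}

We have now all the tools needed for the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
The implications (b)$\Rightarrow$(a)$\Rightarrow$(c) are obvious. For
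the other two we use the following remark. If $V_k$ converges to $J$,
then every cluster point of the sets $V_k$ lies in the zero set $Z(J)$,
by (L1). Conversely, every $x\in Z(J)$ is a limit of points of $V_k$,
for otherwise (L2) would apply to the constant $1$ near $x$.

\smallskip
(c)$\Rightarrow$(d). Uniform limits of holomorphic functions on a
reduced space are holomorphic, so the functions in (c) form a Banach
space. By the closed graph theorem, each of them has an extension $G$
with $\sup|dG|\leq C\sup|f|$.

Let $(H,J)$ be a boundary limit along $a_k$, and write
$\varphi_k=\varphi_{a_k}$ and $V_k=\varphi_k^{-1}(V)$. Let $x_0\in
H\cap Z(J)$, and let $\mathsf p$ be a polynomial of degree $e$ which
vanishes on $Z(J)$. Consider the functions
$$f_k(z):=\mathsf p\big(\varphi_k^{-1}(z)\big)
\Big(\frac{\delta(a_k)}{\Phi(z,a_k)}\Big)^{e+1},$$
which are holomorphic near $\overline D$. By \eqref{transition},
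$$|f_k(\varphi_k(x))|\lesssim|\mathsf p(x)|\,(1+|x|)^{-e-1}
\qquad\hbox{on }\varphi_k^{-1}(D).$$
The right hand side is small for large $|x|$, and $\mathsf p$ tends to
zero uniformly on the part of $V_k$ lying in any fixed ball. Hence
$\sup_{V\cap D}|f_k|\to0$. So there are $G_k\in\cO(D)$ with $G_k=f_k$ on
$V\cap D$ and $\sup|dG_k|\to0$. As $x_0$ is a limit of points of $V_k$,
we get $G_k\circ\varphi_k\to0$ near $x_0$.

Near $x_0$, the functions $\Phi(\varphi_k(x),a_k)/\delta(a_k)$ are
bounded above and below in modulus. Thus a subsequence of
$(f_k-G_k)\circ\varphi_k$ converges there to $\mathsf p$ times a unit.
These functions vanish on $V_k$, and (L2) gives $\mathsf p\in
J\cO_{x_0}$. The polynomials vanishing on $Z(J)$ generate the ideal of
the analytic germ $(Z(J),x_0)$; see \cite{Se}. Hence $J\cO_{x_0}$ is
radical.

\smallskip
(d)$\Rightarrow$(b). We first improve Lemma~\ref{rough} to the uniform
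bound
\begin{equation}\label{uniform}
N_a(f)\leq C\sup|f|\qquad\hbox{for all }a\in D.
\end{equation}
Suppose instead that $\sup|f_k|\leq1$ and $N_{b_k}(f_k)\to\infty$. With
$m$ as in Lemma~\ref{rough}, put
$$\omega_k(z):=\big(\Delta(z,b_k)/\delta(z)\big)^m.$$
Then $\omega_k\gtrsim1$ and $\omega_k(b_k)=1$. These weights satisfy
\eqref{weight} uniformly in $k$, because
$$\Delta(\zeta,b_k)\lesssim\Delta(z,b_k)+\Delta(z,\zeta)\lesssim
\Delta(z,b_k)\,\Delta(z,\zeta)/\delta(z).$$
The numbers $M_k=\sup_aN_a(f_k)/\omega_k(a)$ are finite by
Lemma~\ref{rough}, and they tend to infinity. Choose $a_k$ with
$$\nu_k:=N_{a_k}(f_k)\geq M_k\,\omega_k(a_k)/2,$$
so that $\nu_k\to\infty$. Theorem~\ref{gluing} gives extensions $F_k$
of $f_k/\nu_k$ with $|dF_k|\lesssim\omega_k/\omega_k(a_k)$. The ball
$P(a_k,r_*)$ meets $V$, since $\nu_k\neq0$, and $|F_k|\leq1/\nu_k$ on
$V\cap D$. Therefore the $F_k$ are uniformly bounded on $P(a_k,R)$ for
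each fixed $R$.

If a subsequence of $a_k$ converges in $D$, we may assume that $F_k$
converges locally uniformly to a function $F$ which vanishes on $V$.
Then $F_k-F$ extends $f_k/\nu_k$ and tends to zero on $P(a_k,r_*)$. This
contradicts $N_{a_k}(f_k/\nu_k)=1$.

Otherwise, by Lemma~\ref{limits}, we may assume that the $a_k$ define a
boundary limit $(H,J)$. The metrics $\varphi_k^*\kappa$ converge on the
connected set $H$. So we may also assume that $F_k\circ\varphi_k$
converges locally uniformly on $H$ to a function $F$, which vanishes on
$Z(J)\cap H$ by the remark above. Condition (d), the Nullstellensatz
and Cartan's Theorem~B give $F=\sum u_ip_i$, with $u_i\in\cO(H)$ and
$p_i$ as in (L1). The functions
$$F_k\circ\varphi_k-\sum_iu_i\,p_{i,k}$$
agree with $f_k\circ\varphi_k/\nu_k$ on $V_k$, and they tend to zero on
compact subsets of $H$. The sets $\varphi_k^{-1}(P(a_k,r_*))$ lie in one
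such compact subset for large $k$, and we reach the same contradiction.
This proves \eqref{uniform}.

Now let $f\in H^\infty(V\cap D)$ with $\sup|f|\leq1$. Let $h_a$ be the
extension of $f$ to $P(a,r_*)$ of least norm in $L^2(\mu)$. It is linear
in $f$, it is uniformly bounded on $P(a,r_*/2)$ by \eqref{uniform}, and
it vanishes when $d(a,V\cap D)\geq r_*$. By \eqref{distance}, the weight
$$\omega(z):=\exp\big(-\gamma\,d(z,V\cap D)\big)$$
satisfies \eqref{weight} for a small $\gamma>0$. Theorem~\ref{gluing}
gives an extension $F$, linear in $f$, with $|dF|\leq C\omega$. Join any
$z\in D$ to a nearest point $b\in V\cap D$ by a minimising geodesic.
Along it, the distance to $V\cap D$ is the arc length from $b$. Hence
$$|F(z)|\leq|f(b)|+C\int_0^\infty e^{-\gamma t}\,dt\leq1+C/\gamma,$$
and (b) is proved.
\end{proof}

\section{Transversal Varieties}\label{section:trans}

This section is devoted to Theorem~\ref{thm:trans}. We begin with an
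invariance property. Suppose that $V=y^{-1}(V')$ near $p$, where
$y:(\cc^n,p)\to(\cc^{n'},0)$ is a holomorphic submersion. If $b_k\to p$
and $s_k\to0$, then
$$\big(y(b_k+s_kx)-y(b_k)\big)/s_k\longrightarrow dy_p(x).$$
Since $y$ is open, Lemma~\ref{limits} shows that the limits of the
sequences $(V-b_k)/s_k$ are exactly the pull-backs under $dy_p$ of the
corresponding limits for $V'$. Thus $V$ is reduced at all scales at $p$
if and only if $V'$ is so at $0$. In particular, this notion does not
depend on the holomorphic coordinates.

Now let $p\in V\cap\partial D$, and let $\xi$ be as in
Theorem~\ref{thm:trans}. The flow of $\xi$ preserves $V$. Straightening
it, we obtain $V=y^{-1}(V')$ for a submersion $y$ into $\cc^{n-1}$ whose
fibres are the orbits of $\xi$. Let $a_k\to p$ in $D$ with
$A_{a_k}\to A$, and put
\begin{equation}\label{centres}
c_k=y(a_k),\qquad s_k=\delta(a_k)^{1/2}.
\end{equation}
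Formula \eqref{chart} gives
$$\big(y(\varphi_{a_k}(x))-c_k\big)/s_k\longrightarrow
\ell(x):=dy_p\big(A(0,x')\big).$$
The vectors $A(0,x')$ fill the complex tangent space of $\partial D$ at
$p$, which does not contain $\xi(p)$. So $\ell$ is an isomorphism in the
variable $x'$. The limit domain $H$ contains points with any given
$x'$, and therefore $\ell(H)=\cc^{n-1}$.

Along a subsequence, $(V'-c_k)/s_k$ converges to an ideal $J'$. By
Lemma~\ref{limits}, the corresponding boundary limit is $(H,\ell^*J')$.
It satisfies condition (d) if and only if $J'$ is radical. Moreover,
the map $(y,\rho)$ is a real submersion at $p$, because
$\partial\rho(\xi)\neq0$. Hence all sequences $c_k\to0$ and $s_k\to0^+$
are of the form \eqref{centres} for large $k$. It follows that (d)
holds for all boundary limits at $p$ if and only if $V'$ is reduced at
all scales at $0$, that is, if and only if $V$ is so at $p$. At
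boundary points outside $V$ the limit ideal is the unit ideal. The
first assertion of Theorem~\ref{thm:trans} now follows from
Theorem~\ref{main}.

Finally, let $V$ be weighted homogeneous with weights $\lambda_j>0$,
and $\rho=|z|^2-1$. The Euler field
$\xi=\sum\lambda_jz_j\,\partial/\partial z_j$ is tangent to $V$, and
$\partial\rho(\xi)=\sum\lambda_j|z_j|^2$ is positive on the sphere. Its
flow carries each point of $V\setminus\{0\}$ to the sphere by a linear
automorphism of $V$. This gives the second assertion. \qed

\section{Hypersurfaces, Curves and Cones}\label{final}

We conclude by computing the limits for some natural classes of
singularities. We call $V$ \emph{locally conical} if each of its germs
becomes the germ of a homogeneous cone at its vertex in suitable
holomorphic coordinates.

\begin{theorem}\label{classes}
Let $p$ be a point of an analytic set $V$.
\begin{enumerate}
\item[(i)] If $V$ is reduced at all scales at $p$, then its tangent
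cone at $p$ is a reduced scheme. The converse holds if $V$ is a curve,
or if $p$ is a double point of a hypersurface.
\item[(ii)] Let $V$ be a hypersurface with reduced equation $g$. It is
reduced at all scales at $p$ if and only if there is $c>0$ such that
$$s\sup_{V\cap B(a,s)}|\nabla g|\ \geq\ c\sup_{B(a,s)}|g|$$
for all $a\in V$ near $p$ and all small $s>0$.
\item[(iii)] A locally conical set is reduced at all scales at every
point.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (iii). Let $e(p)$ be the dimension of the space of values
at $p$ of the vector fields tangent to $V$. We use descending induction
on $e=e(p)$, and we may assume that $V$ is a cone and $p=0$. The
homogeneous components of a tangent field are tangent, so $V$ is
invariant under translation by a subspace $E$ of dimension $e$. In a
convergent sequence $(V-b_k)/s_k$ we may thus take $b_k\perp E$. If
$b_k/s_k$ has a bounded subsequence, as always happens when $e=n$, the
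limit is the radical ideal of a translate of $V$. Otherwise we multiply
both $b_k$ and $s_k$ by $\epsilon/|b_k|$, with $\epsilon>0$ small and
fixed, which does not change the sets. Along a subsequence we then have
$s_k\to0$ and $b_k\to p'\notin E$. If $p'\notin V$, the limit is the
unit ideal. If $p'\in V$, the Euler field shows that $e(p')>e$, and the
induction hypothesis applies.

For (ii), consider any charts $\varphi_k$ whose centres tend to $p$ and
whose sizes tend to zero. By Lemma~\ref{growth}, suitable constant
multiples $\widetilde g_k$ of $g\circ\varphi_k$ converge along a
subsequence to a polynomial $g_\infty\neq0$. Then $\varphi_k^{-1}(V)$
converges to $(g_\infty)$. Indeed, in (L2) the quotients
$g_k/\widetilde g_k$ are holomorphic, and they are locally bounded by
the maximum principle on small discs whose boundaries avoid the zeros
of $g_\infty$.

If the inequality in (ii) fails for every $c$, we obtain a limit with
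$g_\infty(0)=0$ such that $\nabla g_\infty$ vanishes on
$Z(g_\infty)\cap B_1$. So $g_\infty$ has a multiple factor. Conversely,
if a limit $g_\infty$ has a multiple factor, then $\nabla g_\infty$
vanishes on $Z(g_\infty)\cap B(x_0,2r)$ for some zero $x_0$ and some
$r>0$. On the balls of radius $r$ centred at zeros of $\widetilde g_k$
tending to $x_0$, the ratio of the two suprema tends to zero. So the
inequality fails.

For (i), take $b_k=p$. Each space $W^R$ in the proof of
Lemma~\ref{limits} has a basis whose initial forms at $p$ are linearly
independent, and all limits of its rescaled elements lie in the span of
those forms. On the other hand, (L2) shows that the limit ideal
contains the initial form of every germ in $\cI_p$. So the limit is the
ideal of the tangent cone, which proves the first claim.

A curve with reduced tangent cone has as many tangent lines as its
multiplicity, so its branches are smooth with distinct tangents. If
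$(b_k-p)/s_k$ has a bounded subsequence, the limit is a translate of
the tangent cone. Otherwise, along a subsequence, at most one rescaled
branch stays at bounded distance from the origin, and (iii) applies to
that branch.

Finally, let $p$ be a double point of $\{g=0\}$, and let $\mathsf q$ be
the quadratic part of $g$ at $p$. The tangent cone is reduced when
$\mathsf q$ has rank at least two. We have
$$g(b_k+s_kx)=g(b_k)+s_k\,dg_{b_k}(x)+s_k^2\big(\mathsf q(x)+o(1)\big).$$
So $g_\infty$ is either affine, or quadratic with leading part
proportional to $\mathsf q$. In both cases it has no multiple factor.
\end{proof}

Finite unions of linear subspaces are locally conical. So is the
variety of all matrices of a given size and of rank at most $r$, since
each of its germs is the product of a smooth germ and a variety of the
same kind. By Theorem~\ref{thm:trans}, all of them have the bounded
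extension property in the Euclidean unit ball. The cone over a plane
projective curve has the property if and only if all singular points of
the curve are ordinary multiple points. The cone over a projective
surface with Rational Double Points has it if and only if all these
points are of type $A_k$. For instance, the normal cone
$$z_1z_2^2+z_3^3+z_4^3=0$$
carries a bounded holomorphic function with no Bloch extension to the
ball of $\cc^4$.

Tangent cones alone do not decide the question in general. The surface
$z_2^2z_3-z_1^3+z_3^4=0$ has an isolated singularity with reduced
tangent cone. However, with centres $(0,0,t)$ and scales $t^{5/4}$ it
converges to the ideal $(x_2^2)$ as $t\to0^+$. Its product with $\cc$
therefore lacks the bounded extension property in the ball of $\cc^4$.

Our last application needs no transversality.

\begin{theorem}\label{double}
Let $V$ be a hypersurface in an open set $U\subset\cc^n$, where
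$n\geq2$, with at most double points. Then $V$ has the bounded
extension property in every smooth strictly pseudoconvex domain
$D\Subset U$ if and only if the Hessian of a reduced local equation has
rank at least four at each singular point.
\end{theorem}

\begin{proof}
Let $a_k\to p\in V\cap\partial D$ define a boundary limit, and let $g$
be a reduced equation at $p$. Writing $\delta_k=\delta(a_k)$, we have
$$g(\varphi_{a_k}(x))=g(a_k)+\delta_k^{1/2}\,l_k(x')+
\delta_k\big(c\,x_1+\mathsf q(x')+o(1)\big).$$
Here $c$ is the normal derivative of $g$ at $p$, the linear forms $l_k$
converge to the complex tangential part of $dg_p$, and $\mathsf q$ is
the quadratic part of $g$ on the complex tangent space. If $\lim
l_k\neq0$, the polynomial $g_\infty$ is affine. If $c\neq0$, or if
$\mathsf q$ has rank at least two, then $g_\infty$ is the sum of an
affine function of $x'$ and a multiple of $c\,x_1+\mathsf q(x')$, and
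it has no multiple factor. These cases cover all regular points. They
also cover the singular points where the Hessian has rank at least
four, since restriction to a hyperplane lowers the rank by at most two.
So the condition is sufficient, by Theorem~\ref{main}.

Conversely, suppose that the Hessian at a singular point $p$ has rank
one, two or three. Then its restriction to some hyperplane has rank
exactly one. Let $D$ be a small ball with $p\in\partial D$ and with
that hyperplane as its complex tangent space at $p$. Take $a_k$ on the
inner normal. Then $g(a_k)=O(\delta_k^2)$, $l_k=O(\delta_k)$ and $c=0$.
The limit $g_\infty=\mathsf q$ is the square of a linear form, and it
vanishes at the point $0\in H$. Hence condition (d) fails.
\end{proof}

\end{document}
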